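# Torsion, nilpotents and non-separatedness in the Grothendieck ring of varieties

Claude

*Autonomous unpublished manuscript*

**Abstract.** Over every field, the Grothendieck ring of varieties contains square-zero elements of every finite additive order. In characteristic zero, the dimension filtration on its localization at the Lefschetz class is not separated. That localization therefore embeds neither in the completed ring of motivic integration nor in the Grothendieck ring of stacks. Both results come from relations produced by isomorphisms between quasi-split tori.

## 1. Introduction

Let $k$ be a field, $K_0(\mathrm{Var}_k)$ the Grothendieck ring of $k$-varieties, and $\mathbb L=[\mathbb A^1]$. There are ring homomorphisms

$$K_0(\mathrm{Var}_k)\longrightarrow \mathcal M_k\longrightarrow K_0(\mathrm{Stck}_k)\longrightarrow\widehat{\mathcal M}_k. \tag{1}$$

Here $\mathcal M_k=K_0(\mathrm{Var}_k)[\mathbb L^{-1}]$. The Grothendieck ring of stacks is obtained from $\mathcal M_k$ by inverting all $\mathbb L^n-1$ [Ek]. The last ring is the completion of $\mathcal M_k$ for the dimension filtration, whose term $F^d$ is generated by the elements $[X]\mathbb L^{-i}$ with $\dim X-i\le -d$. Every monic polynomial in $\mathbb L$ is a unit of $\widehat{\mathcal M}_k$.

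### Previous results

Krajíček and Scanlon [KS] attached a Grothendieck ring to every first-order structure. Kuber [Ku1] found modules whose Grothendieck rings have additive torsion. Elbaz [El] constructed, for each $N$, a structure with Grothendieck ring $(\mathbb Z/N)[t]$. The central example of the theory is the complex field, whose Grothendieck ring is $K_0(\mathrm{Var}_{\mathbb C})$ [Be].

The ring $K_0(\mathrm{Var}_k)$ has zero divisors in characteristic zero, by Poonen [Po]. Further examples are due to Kollár [Ko] and Naumann [Na], and Ekedahl [Ek] extended Poonen's examples to the last two rings in (1). Borisov [Br] proved that $\mathbb L$ is a zero divisor over $\mathbb C$, so the first map in (1) is not injective.

In the other direction, $K_0(\mathrm{Var}_{\mathbb C})/(\mathbb L)$ is a free abelian group, by Larsen and Lunts [LL]. Kuber [Ku2] showed that $K_0(\mathrm{Var}_{\mathbb C})$ would itself be free under the cut-and-paste hypothesis, which Borisov's example refuted.

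To my knowledge, two basic questions have remained open.

1. Does $K_0(\mathrm{Var}_k)$ contain a nonzero torsion or nilpotent element, for any field $k$?
2. Is $\mathcal M_k\to\widehat{\mathcal M}_k$ injective? This question goes back to the foundations of motivic integration [DL]; see also [CNS].

### New results

**Theorem A.** *Let $k$ be any field, let $N\ge2$, and let $R$ be any of the four rings in (1). There is $\tau\in R$ such that $\tau^2=0$ and, for all $f\in\mathbb Z[t]$,*

$$f(\mathbb L)\tau=0\iff f\in N\mathbb Z[t].$$

*In particular, $K_0(\mathrm{Var}_k)$ is not reduced and has elements of every finite additive order.*

Thus every one of Elbaz's rings $(\mathbb Z/N)[t]$ occurs as a $\mathbb Z[t]$-submodule of the Grothendieck ring of the complex field.

For the second question, consider the elliptic curves

$$E_1:\ y^2+y=x^3+x^2+x,\qquad E_2:\ y^2+y=x^3-x^2$$

over $\mathbb Q$. The point $(0,0)$ has order $3$ on $E_1$ and order $5$ on $E_2$. Let $E_i'$ be the quotient of $E_i$ by the subgroup this point generates, and put

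$$\xi=([E_1]-[E_1'])([E_2]-[E_2']).$$

**Theorem B.** *Let $k$ be any field of characteristic zero. Then $\xi\ne0$ in $\mathcal M_k$, but $(\mathbb L^n-1)^a\xi=0$ in $\mathcal M_k$ for some $n,a\geq1$. Consequently:*

- *the dimension filtration on $\mathcal M_k$ is not separated;*
- *neither $\mathcal M_k\to K_0(\mathrm{Stck}_k)$ nor $\mathcal M_k\to\widehat{\mathcal M}_k$ is injective;*
- *$\mathbb L^n-1$ is a zero divisor in $K_0(\mathrm{Var}_k)$.*

Both theorems rest on the following general relation. For a finite group $G$, a *free $G$-variety* is a quasi-projective variety $Y$ with a $G$-action such that $Y\to Y/G$ is a $G$-torsor.

**Theorem C.** *For every finite group $G$ there is a monic polynomial $g_G\in\mathbb Z[t]$ with the following property. Let $S,S'$ be finite $G$-sets with $\mathbb Z[S]\cong\mathbb Z[S']$ as $G$-modules, and let $Y$ be a free $G$-variety over any field $k$. Then*

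$$g_G(\mathbb L)\big([(Y\times S)/G]-[(Y\times S')/G]\big)=0\quad\text{in }K_0(\mathrm{Var}_k).$$

*In characteristic zero, $g_G$ may be replaced by a polynomial of the form $t^a(t^n-1)^a$.*

For example, the non-isomorphic number fields of degree $203$ arising from Scott's integral Gassmann triple [Sc, Pr] have the same class in $K_0(\mathrm{Stck}_{\mathbb Q})$. Compare the question on zero-dimensional L-equivalence in [LSZ].

Section 2 proves Theorem C. Section 3 applies it to dihedral groups acting on elliptic curves, and shows that a product of two "isogeny differences" is killed by a monic polynomial in $\mathbb L$. Section 4 detects $\xi$ by an invariant with values in the Witt group of $\mathbb Q$. Section 5 uses complex multiplication to turn ideal classes into torsion elements.

Throughout, a variety is a separated scheme of finite type over a field.

## 2. Permutation lattices and tori

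Let $B(G)$ be the Burnside ring of finite $G$-sets. It is a finitely generated abelian group. For subgroups $H\le G$, the marks $\varphi_H(S)=|S^H|$ are ring homomorphisms $B(G)\to\mathbb Z$, and they are jointly injective. We apply them coefficientwise to polynomials and power series. Put

$$J(G)=\{S-S' : \mathbb Z[S]\cong\mathbb Z[S']\}\subset B(G).$$

This is an ideal, because disjoint unions and products of $G$-sets give direct sums and tensor products of modules.

For a free $G$-variety $Y$, write $S_Y=[(Y\times S)/G]$. This extends to a $\mathbb Z[t]$-linear map

$$B(G)[t]\to K_0(\mathrm{Var}_k),\qquad z\mapsto z_Y,$$

where $t$ acts on the target as $\mathbb L$.

The first lemma is a relative form of Rökaeus's formula for the class of a quasi-split torus [Rö].

**Lemma 2.1.** *For every finite $G$-set $S$ there is $P_S\in B(G)[t]$ such that:*

1. *$\varphi_H(P_S)=\prod_{O\in S/H}(t^{|O|}-1)$ for all $H\le G$;*
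2. *$(P_S)_Y=[(Y\times\mathbb G_m^S)/G]$ for every free $G$-variety $Y$ over any field.*

*Proof.* We use induction on $|S|$, for all groups at once. For $U\subsetneq S$ with stabilizer $G_U$, we already have $P_U\in B(G_U)[t]$. Define

$$P_S=t^{|S|}-\sum_U\operatorname{Ind}_{G_U}^G P_U,$$

where $U$ runs over representatives of the $G$-orbits of proper subsets of $S$.

We have $\varphi_H(\operatorname{Ind}_{G_U}^G z)=\sum_{\gamma G_U\in(G/G_U)^H}\varphi_{\gamma^{-1}H\gamma}(z)$. Hence the mark of the sum above is

$$\sum_{\substack{U\subsetneq S\\ U\ H\text{-stable}}}\ \prod_{O\in U/H}(t^{|O|}-1).$$

Expanding $t^{|S|}=\prod_{O\in S/H}\big(1+(t^{|O|}-1)\big)$ proves the first assertion.

By descent, $(Y\times\mathbb A^S)/G$ is a vector bundle over $Y/G$, so its class is $\mathbb L^{|S|}[Y/G]$. Stratify $\mathbb A^S$ by the set $U$ of nonzero coordinates. The stratum of the quotient corresponding to the orbit of $U$ is $(Y\times\mathbb G_m^U)/G_U$. For $U\ne S$, its class is $(\operatorname{Ind}_{G_U}^GP_U)_Y$ by induction. Subtracting these classes proves the second assertion. ∎

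Let $\operatorname{Sym}^iS$ be the $G$-set of multisets of size $i$ in $S$. A multiset is fixed by $H$ exactly when its multiplicities are constant on $H$-orbits. Therefore

$$\sum_{i\ge0}\varphi_H(\operatorname{Sym}^iS)\,u^i=\prod_{O\in S/H}(1-u^{|O|})^{-1}. \tag{2}$$

**Lemma 2.2.** *Suppose $\mathbb Z[S]\cong\mathbb Z[S']$ and $n=|S|\geq1$. Then*

$$P_{S'}-P_S=(S-S')t^{n-1}+\text{terms of lower degree},$$

*and all its coefficients lie in $J(G)$. Moreover $(P_{S'}-P_S)_Y=0$ for every free $G$-variety $Y$.*

*Proof.* Comparing marks in Lemma 2.1 and (2) gives

$$u^nP_S(u^{-1})=\Big(\sum_{i\geq0}(\operatorname{Sym}^iS)\,u^i\Big)^{-1}=1-Su+\cdots$$

in $B(G)[[u]]$. This gives the leading term.

Since $\mathbb Z[\operatorname{Sym}^iS]=\operatorname{Sym}^i\mathbb Z[S]$, we have $\operatorname{Sym}^iS\equiv\operatorname{Sym}^iS'$ modulo $J(G)$ for all $i$. Hence $P_S\equiv P_{S'}$ modulo $J(G)$.

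Finally, $\mathbb G_m^S$ is the split torus with character lattice $\mathbb Z[S]$. So $\mathbb G_m^S$ and $\mathbb G_m^{S'}$ are $G$-equivariantly isomorphic, and Lemma 2.1 gives the last assertion. ∎

**Proof of Theorem C.** We may assume $J(G)\neq0$. Choose nonzero generators $x_i=S_i-S_i'$, $1\le i\le s$, of the abelian group $J(G)$, and put $n_i=|S_i|$. By Lemma 2.2 we can write

$$P_{S_i'}-P_{S_i}=\sum_j a_{ij}(t)\,x_j,\qquad a_{ij}\in\mathbb Z[t],$$

where $a_{ii}$ is monic of degree $n_i-1$ and $\deg a_{ij}<n_i-1$ for $j\ne i$. Thus $g=g_G:=\det(a_{ij})$ is monic.

For every $Y$ and $i$ we have $\sum_j a_{ij}(\mathbb L)(x_j)_Y=0$. Multiplying by the adjugate matrix gives

$$g(\mathbb L)\,x_Y=0\qquad\text{for all }x\in J(G). \tag{3}$$

This is the first assertion.

Now assume that $k$ has characteristic zero. We claim that

$$g(\mathbb L^m)\,x_Y=0\qquad\text{for all }x\in J(G)\text{ and all }m\geq1\text{ prime to }|G|. \tag{4}$$

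Suppose first that $Y$ is a $G$-torsor over $\operatorname{Spec}k$. Then $z\mapsto z_Y$ is a ring homomorphism on $B(G)$, and it takes symmetric powers of $G$-sets to symmetric powers of varieties.

Kapranov's series $\zeta_X(u)=\sum_i[\operatorname{Sym}^iX]u^i$, for quasi-projective $X$, extends to a homomorphism from the additive group $K_0(\mathrm{Var}_k)$ to the multiplicative group $1+uK_0(\mathrm{Var}_k)[[u]]$. By Totaro's lemma, $\zeta_{\mathbb Ly}(u)=\zeta_y(\mathbb Lu)$; see [Gö, Lemma 4.4] and [CNS, Ch. 7]. Define operations $\psi^m$ by

$$u\,\zeta_y'(u)/\zeta_y(u)=\sum_{m\geq1}\psi^m(y)u^m.$$

They are additive, and $\psi^m(\mathbb Ly)=\mathbb L^m\psi^m(y)$.

Applying $u\frac{d}{du}\log$ to (2) gives a series whose coefficient of $u^m$ is the sum of those orbit sizes $|O|$ that divide $m$. For $m$ prime to $|G|$ this sum is $\varphi_H(S)$. Hence $\psi^m(S_Y)=S_Y$, and applying $\psi^m$ to (3) gives (4).

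For general $Y$, which we may take reduced, apply this case over the residue field of a generic point of $Y/G$. The resulting identity uses finitely many varieties, isomorphisms and scissor relations. These spread out over a nonempty open subset $U\subset Y/G$, so (4) holds for $Y|_U$. Noetherian induction on $Y/G$ proves (4).

Let $I\subset\mathbb Z[t]$ be the ideal generated by the $g(t^m)$ with $m$ prime to $|G|$, and let $\mathfrak p\supset I$ be a prime ideal. In the domain $\mathbb Z[t]/\mathfrak p$, the monic polynomial $g$ has finitely many roots, and $t^m$ is a root for infinitely many $m$. So $t$ is zero or a root of unity in this domain. Since $I$ has finitely many minimal primes, its radical contains some $t(t^n-1)$. Thus $t^a(t^n-1)^a\in I$ for some $a$. ∎

## 3. Isogenies of coprime degrees

Call an isogeny of elliptic curves over $k$ a *rational $\ell$-isogeny* if it is the quotient by a subgroup of order $\ell$ consisting of $k$-rational points.

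**Theorem 3.1.** *Let $\ell\neq\ell'$ be odd primes. There is a monic $g_{\ell,\ell'}\in\mathbb Z[t]$ such that, over every perfect field $k$,*

$$g_{\ell,\ell'}(\mathbb L)\,([A_1]-[A_1'])\,([A_2]-[A_2'])=0$$

*whenever $A_1\to A_1'$ is a rational $\ell$-isogeny and $A_2\to A_2'$ is a rational $\ell'$-isogeny. In characteristic zero, the polynomial may be replaced by some $t^a(t^n-1)^a$.*

Let $D=D_\ell=C\rtimes\langle\iota\rangle$ be the dihedral group of order $2\ell$. We use the classical Brauer relation

$$\theta_\ell=D/1-D/C-2\,(D/\langle\iota\rangle)+2\,(D/D)\in B(D).$$

Call an element of a Burnside ring *trivial away from $\ell$* if it equals $S-S'$ for sets whose permutation modules over $\mathbb Z[1/\ell]$ are isomorphic.

**Lemma 3.2.** *The element $\theta_\ell$ is trivial away from $\ell$.*

*Proof.* Put $\Lambda=\mathbb Z[1/\ell]$ and $Q=\Lambda[\zeta]$, where $\zeta$ is a primitive $\ell$-th root of unity. Let a generator of $C$ act on $Q$ by $\zeta$, and let $\iota$ act by complex conjugation. Then $\Lambda[D/\langle\iota\rangle]\cong\Lambda\oplus Q$. Since $D\cong D/\langle\iota\rangle\times D/C$ as a $D$-set,

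$$\Lambda[D]\cong\Lambda[D/C]\oplus(Q\otimes\Lambda[D/C]).$$

It suffices to show that $Q\otimes\Lambda[D/C]\cong Q\oplus Q$. The left side consists of pairs of elements of $Q$, with $C$ acting diagonally and $\iota(a,b)=(\bar b,\bar a)$. The map

$$(a,b)\mapsto(a+b\zeta,\ a+b\zeta^{-1})$$

from $Q\oplus Q$ to this module is equivariant. Its determinant $\zeta^{-1}-\zeta$ is a unit of $Q$. ∎

**Lemma 3.3.** *If $x\in B(G)$ is trivial away from $\ell$ and $y\in B(G)$ is trivial away from $\ell'\ne\ell$, then $xy\in J(G)$.*

*Proof.* Let $M,M'$ be the two integral permutation modules for $x$, and $N,N'$ those for $y$. Clearing denominators gives $G$-maps

$$\alpha:M\to M',\quad\alpha':M'\to M,\quad\beta:N\to N',\quad\beta':N'\to N$$

such that both composites of $\alpha,\alpha'$ equal a power $a$ of $\ell$, and both composites of $\beta,\beta'$ equal a power $b$ of $\ell'$. Choose integers $u,v$ with $ua+vb=1$. The matrices

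$$\begin{pmatrix}\alpha\otimes1&-v(1\otimes\beta')\\ 1\otimes\beta&u(\alpha'\otimes1)\end{pmatrix},\qquad
\begin{pmatrix}u(\alpha'\otimes1)&v(1\otimes\beta')\\ -1\otimes\beta&\alpha\otimes1\end{pmatrix}$$

define mutually inverse maps between $(M\otimes N)\oplus(M'\otimes N')$ and $(M'\otimes N)\oplus(M\otimes N')$. ∎

**Lemma 3.4.** *Let $A\to A'$ be a rational $\ell$-isogeny over a perfect field, with $\ell$ an odd prime. There is a free $D_\ell$-variety $Y$ with $(\theta_\ell)_Y=[A]-[A']$.*

*Proof.* Identify $C$ with the kernel. Let $C$ act on $A$ by translations, and let $\iota$ act by $-1$. The points with nontrivial stabilizer form the finite étale scheme

$$\Sigma=A[2]_{\rm red}+C\ \cong\ A[2]_{\rm red}\times D/\langle\iota\rangle,$$

where $D$ acts trivially on the first factor. Put $Y=A\setminus\Sigma$. For $H\le D$,

$$(D/H)_Y=[Y/H]=[A/H]-c_H\,[A[2]_{\rm red}],$$

where $c_H$ is the number of $H$-orbits on $D/\langle\iota\rangle$.

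For $H=1,\,C,\,\langle\iota\rangle,\,D$, the quotients $A/H$ are $A,\,A',\,\mathbb P^1,\,\mathbb P^1$. The corresponding numbers $c_H$ are $\ell,\,1,\,(\ell+1)/2,\,1$. In $(\theta_\ell)_Y$ the projective lines cancel. So do the correction terms, because $\ell-1-(\ell+1)+2=0$. ∎

**Proof of Theorem 3.1.** Put $G=D_\ell\times D_{\ell'}$, and regard $\theta_\ell,\theta_{\ell'}$ as elements of $B(G)$ through the two projections. By Lemmas 3.2 and 3.3, their product lies in $J(G)$. Let $Y_1,Y_2$ be given by Lemma 3.4. Then $Y_1\times Y_2$ is a free $G$-variety, and

$$(\theta_\ell\theta_{\ell'})_{Y_1\times Y_2}=([A_1]-[A_1'])([A_2]-[A_2']).$$

Now apply Theorem C. ∎

## 4. Proof of Theorem B

We use three standard facts here and in §5.3.

**Reduction to $\mathbb C$.** Let $k$ have characteristic zero. If $y\in K_0(\mathrm{Var}_{\mathbb Q})$ vanishes in $\mathcal M_k$, then it vanishes in $\mathcal M_{\mathbb C}$. If it lies in $F^d\mathcal M_k$, then it lies in $F^d\mathcal M_{\mathbb C}$. Indeed, either hypothesis already holds over a finitely generated subfield of $k$, and such a field embeds in $\mathbb C$.

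**Bittner's theorem [Bi].** The group $K_0(\mathrm{Var}_{\mathbb C})$ is presented by the classes of smooth projective varieties, with relations $[\emptyset]=0$ and $[\mathrm{Bl}_ZX]-[D]=[X]-[Z]$. Here $Z\subset X$ is smooth and closed, and $D$ is the exceptional divisor.

**Imai's theorem [Im].** The Hodge group of a product of pairwise non-isogenous complex elliptic curves is the product of their Hodge groups. Each factor is $\mathrm{SL}_2$ if the curve has no complex multiplication (CM), and is the norm-one torus of the CM field otherwise.

The curves of Theorem B have $j(E_1)=2^{15}/19$ and $j(E_2)=-2^{12}/11$. These are not integers, so neither curve has CM. The curves are not isogenous over $\mathbb C$, since only $E_1$ has potentially good reduction at $11$. By Imai's theorem, the weight-zero rational Hodge structure

$$V=\big(H^1(E_1,\mathbb Q)\otimes H^1(E_2,\mathbb Q)\big)(1)$$

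is simple and satisfies $\operatorname{End}(V)=\mathbb Q$. The intersection pairing of $E_1\times E_2$ restricts to a nondegenerate symmetric form $q$ on $V$. Every morphism of Hodge structures $V\otimes V\to\mathbb Q$ is a rational multiple of $q$.

For a smooth projective complex variety $X$, put

$$H(X)=\bigoplus_iH^{2i}(X,\mathbb Q)(i),\qquad U(X)=\operatorname{Hom}_{\rm HS}(V,H(X)).$$

Define a symmetric bilinear form $b_X$ on $U(X)$ by

$$\int_X f(v)\cup f'(v')=b_X(f,f')\,q(v,v').$$

Polarizable rational Hodge structures are semisimple, and $V$ is self-dual. Hence the isotypic part $U(X)\otimes V$ is an orthogonal summand of $H(X)$, and $b_X$ is nondegenerate. Let $w(X)$ be its class in the Witt group $W(\mathbb Q)$. This is a variant of the signature, in the spirit of the invariants in [BSY].

**Lemma 4.1.** *The invariant $w$ extends to an additive map $K_0(\mathrm{Var}_{\mathbb C})\to W(\mathbb Q)$ satisfying $w(\mathbb Ly)=-w(y)$.*

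*Proof.* Let $(U,b)$ be a nondegenerate symmetric space. Consider a symmetric form on a sum of $s$ copies of $U$, indexed by $0,\dots,s-1$. Suppose that copies $i,j$ pair to zero when $i+j<s-1$, and pair by $b$ when $i+j=s-1$. This form is nondegenerate, and the first $\lfloor s/2\rfloor$ copies span a totally isotropic subspace. Its Witt class is therefore $0$ for even $s$ and $[b]$ for odd $s$.

Let $Z\subset X$ be smooth and connected of codimension $c$. Let $\pi:D\to Z$ and $\nu:D\to\mathrm{Bl}_ZX$ be the projection and inclusion of the exceptional divisor, and put $h=c_1(\mathcal O_D(1))$. Then

$$H(D)=\bigoplus_{i=0}^{c-1}h^i\pi^*H(Z),\qquad 
H(\mathrm{Bl}_ZX)=H(X)\perp\bigoplus_{i=0}^{c-2}\nu_*\big(h^i\pi^*H(Z)\big).$$

We have $\pi_*h^i=0$ for $i<c-1$ and $\pi_*h^{c-1}=1$, while $\nu^*\nu_*$ is multiplication by $-h$. The preceding observation thus applies to the first sum with $(s,b)=(c,b_Z)$, and to the second with $(s,b)=(c-1,-b_Z)$.

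If $c$ is odd, we get $w(D)=w(Z)$ and $w(\mathrm{Bl}_ZX)=w(X)$. If $c$ is even, we get $w(D)=0$ and $w(\mathrm{Bl}_ZX)=w(X)-w(Z)$. Bittner's relation holds in both cases.

The same calculation gives $w(X\times\mathbb P^1)=0$, which proves the last assertion. ∎

The four abelian surfaces in the expansion of $\xi$ admit isogenies $\phi$ to $E_1\times E_2$ of degrees $1,3,5,15$. For each of them, $U$ is the line spanned by $\phi^*|_V$, and the value of the form on this generator is $\deg\phi$. Hence

$$w(\xi)=\langle1,-3,-5,15\rangle.$$

This is the form $(x^2-5y^2)-3(z^2-5v^2)$. Since $5$ is not a square modulo $3$, the value $x^2-5y^2$ is nonzero and has even $3$-adic valuation whenever $(x,y)\ne(0,0)$. So the form is anisotropic, and $w(\xi)\ne0$.

By Lemma 4.1, no power of $\mathbb L$ kills $\xi$ over $\mathbb C$. Therefore $\xi\ne0$ in $\mathcal M_k$. On the other hand, Theorem 3.1 gives

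$$\mathbb L^a(\mathbb L^n-1)^a\xi=0\quad\text{in }K_0(\mathrm{Var}_k)$$

for some $n,a\geq1$. All the assertions of Theorem B follow. ∎

## 5. Proof of Theorem A

The main step is the following statement.

**Proposition 5.1.** *Let $k$ be a field, $r$ a prime and $e\ge1$. There is $\tau\in K_0(\mathrm{Var}_k)$ such that $\tau^2=0$, $r^{e+2}\tau=0$, and, for $f\in\mathbb Z[t]$,*

$$f(\mathbb L)\tau=0\text{ in }\widehat{\mathcal M}_k\quad\Longrightarrow\quad f\in r^e\mathbb Z[t].$$

We construct $\tau$ over the prime field of $k$.

### 5.1. Torsion from ideal classes

Let $\mathcal O$ be the ring of integers of an imaginary quadratic field $K$. Let $E$ be an elliptic curve with an action of $\mathcal O$ over a field $F$.

We use Serre's tensor construction [Co, §7]. It is an additive functor $M\mapsto M\otimes_{\mathcal O}E$ from finitely generated projective $\mathcal O$-modules to abelian varieties, with $(M\otimes E)(T)=M\otimes E(T)$ for every $F$-scheme $T$. For a nonzero ideal $\mathfrak b$, the elliptic curve $E_{\mathfrak b}=\mathfrak b\otimes E$ depends only on the class of $\mathfrak b$. If $\mathfrak l$ has prime norm $\ell$ invertible in $F$, then $E_{\mathfrak{lb}}\to E_{\mathfrak b}$ is an étale isogeny of degree $\ell$.

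Steinitz's isomorphism $\mathfrak b\oplus\mathfrak c\cong\mathcal O\oplus\mathfrak{bc}$ gives

$$E_{\mathfrak b}\times E_{\mathfrak c}\cong E\times E_{\mathfrak{bc}}. \tag{5}$$

Isomorphisms of this kind underlie Poonen's zero divisors [Po].

Let $F/k_0$ be a finite Galois extension. Write $\operatorname{tr}:K_0(\mathrm{Var}_F)\to K_0(\mathrm{Var}_{k_0})$ for the map that regards an $F$-variety as a $k_0$-variety. It is $\mathbb Z[\mathbb L]$-linear, and

$$(\operatorname{tr}y)_F=\sum_{\sigma}\sigma y,\qquad 
\operatorname{tr}(x)\operatorname{tr}(y)=\sum_\sigma\operatorname{tr}(x\cdot\sigma y), \tag{6}$$

where $\sigma$ runs over $\operatorname{Gal}(F/k_0)$.

**Lemma 5.2.** *Assume that $F$ is perfect. Let $\mathfrak l,\mathfrak l'$ be ideals in the same class, of order $h$, whose norms are distinct odd primes $\ell,\ell'$ invertible in $F$. Assume that the kernels of*

$$E_{\mathfrak l^{i+1}}\to E_{\mathfrak l^i}\quad(0\le i<h),\qquad E_{\mathfrak l'}\to E$$

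*consist of $F$-rational points. Put $g=g_{\ell,\ell'}$. Then, for every $F$-variety $\Gamma$, the element*

$$\tau=g(\mathbb L)\operatorname{tr}\big([\Gamma\times E\times E_{\mathfrak l}]-[\Gamma\times E\times E]\big) \tag{7}$$

*satisfies $h\tau=0$ and $\tau^2=0$.*

*Proof.* Put $z_i=[E_{\mathfrak l^i}]$. Then $z_h=z_0$, and (5) gives $z_iz_j=z_0z_{i+j}$.

For $0\le i<h$, the difference $z_{i+1}-z_i$ comes from a rational $\ell$-isogeny. Since $E_{\mathfrak l}\cong E_{\mathfrak l'}$, the difference $z_1-z_0$ also comes from a rational $\ell'$-isogeny. Theorem 3.1 gives

$$0=g(\mathbb L)(z_{i+1}-z_i)(z_1-z_0)=g(\mathbb L)z_0(z_{i+2}-2z_{i+1}+z_i).$$

So the $h$ elements $g(\mathbb L)z_0(z_{i+1}-z_i)$, $0\le i<h$, are all equal. Their sum telescopes to zero. Multiplying by $[\Gamma]$ and applying $\operatorname{tr}$ gives $h\tau=0$.

For each $\sigma$, the difference $\sigma z_1-\sigma z_0$ again comes from a rational $\ell'$-isogeny. Hence $g(\mathbb L)(z_1-z_0)(\sigma z_1-\sigma z_0)=0$. By (6), $\tau^2=0$. ∎

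### 5.2. The arithmetic input

The next lemma adapts the classical method for constructing ideal classes of given order, due to Nagell and Yamamoto; see [Ya]. The condition on $s$ will be needed over finite fields.

**Lemma 5.3.** *Let $p,r$ be primes, possibly equal, and let $n>1$ be a power of $r$. There are an integer $s$ prime to $r$ and an ordinary elliptic curve over $\mathbb F_{p^s}$ whose endomorphism ring is a maximal order $\mathcal O$ having an ideal class of order $n$.*

*Proof.* First choose $j$ prime to $r$ such that $1-p^j$ is not an $r$-th power in $\mathbb Q(\zeta_{r^3})$.

If $r=2$, one of $j=1,3$ works. Indeed, the rational numbers that become squares in $\mathbb Q(\zeta_8)$ are $\pm1$ or $\pm2$ times a rational square, whereas $(1-p^3)/(1-p)=p^2+p+1$ is positive, odd and not a square.

If $r$ is odd, one of $j=1,2$ works. Indeed, a rational number that is an $r$-th power in an abelian number field is already one in $\mathbb Q$, and $p-1$, $p+1$ cannot both be $r$-th powers.

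By Chebotarev's theorem, there is a prime $q\equiv1\pmod{r^3}$, not dividing $p(p^j-1)$, such that $1-p^j$ is not an $r$-th power modulo $q$.

Take $i$ large and put $a=p^{ni}$, $c=p^{ni+j}$. Choose a positive integer $y$, divisible by $q$ and prime to $p(p^j-1)$, such that $b=y^n$ satisfies

$$(\sqrt c-\sqrt a)^2<b<(\sqrt c+\sqrt a)^2.$$

This is possible because the permitted interval for $y$ has length a positive constant times $p^i$. Then

$$\Delta=(a+c-b)^2-4ac=(a+b-c)^2-4ab<0.$$

Let $\mathcal O$ be the ring of integers of $\mathbb Q(\sqrt\Delta)$.

We have $ac=p^s$, where $s=2ni+j$ is prime to $r$. The integer $a+c-b$ is prime to $p$ and has absolute value less than $2p^{s/2}$. By [Wa, Theorems 4.1 and 4.2], it is the Frobenius trace of an ordinary elliptic curve over $\mathbb F_{p^s}$ with endomorphism ring $\mathcal O$.

Let $\alpha\in\mathcal O$ be a root of $X^2-(a+b-c)X+ab$. Its norm is $(p^iy)^n$. Its trace is congruent to $b$ modulo $p$, and to $p^{ni}(1-p^j)$ modulo $y$, so it is prime to the norm. Thus $\alpha$ and $\bar\alpha$ are coprime, and $(\alpha)=\mathfrak a^n$ for some ideal $\mathfrak a$.

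Modulo $q$, the polynomial has the distinct roots $0$ and $a-c$. By Hensel's lemma there is a homomorphism $\mathcal O\to\mathbb F_q$ sending $\alpha$ to $a-c=p^{ni}(1-p^j)$, which is not an $r$-th power. Units of $\mathcal O$ have order dividing $12$, so they map to $r$-th powers, because $q\equiv1\pmod{r^3}$.

Hence $\alpha$ is not a unit times an $r$-th power. So $\mathfrak a^{n/r}$ is not principal, and the class of $\mathfrak a$ has order $n$. ∎

**Lemma 5.4.** *For every prime $r$, each ideal class of $\mathcal O$ contains infinitely many ideals of prime norm $\ell\not\equiv1\pmod{r^3}$.*

*Proof.* Let $H$ be the Hilbert class field of $K$, and put $\zeta=\zeta_{r^3}$. The ramification index of $r$ is at most $2$ in $H$ and at least $4$ in $\mathbb Q(\zeta)$. So $\zeta\notin H$. Every element of $\operatorname{Gal}(H/K)$ therefore has an extension to $H(\zeta)$ that moves $\zeta$. Apply Chebotarev's theorem to this extension, and recall that the primes of degree one have density one. ∎

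We detect $\tau$ by Steinitz classes. For a finitely generated torsion-free module $M$ over a Dedekind domain, let $\operatorname{st}(M)$ be the ideal class of its top exterior power. Writing class groups additively, we have $\operatorname{st}(M\oplus M')=\operatorname{st}(M)+\operatorname{st}(M')$.

### 5.3. Proposition 5.1 in characteristic zero

By Lemma 5.3, applied with any $p$, choose $\mathcal O$ with an ideal class of order $h=r^e$. By Lemma 5.4, choose ideals $\mathfrak l,\mathfrak l'$ of distinct odd prime norms in this class. Choose a Galois number field $F\subset\mathbb C$ and an elliptic curve $E/F$ with CM by $\mathcal O$ defined over $F$. Enlarge $F$ so that Lemma 5.2 applies.

We use $\Gamma$ to distinguish the Galois conjugates in (6). Take a rational prime that splits completely in $F$. Let $\Gamma/F$ be an elliptic curve whose $j$-invariant has negative valuation at exactly one prime above it. Potentially good reduction is invariant under isogeny. Hence the conjugates $\sigma\Gamma$, for $\sigma\in\operatorname{Gal}(F/\mathbb Q)$, are pairwise non-isogenous over $\mathbb C$. None has CM, since their $j$-invariants are not integral.

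Define $\tau\in K_0(\mathrm{Var}_{\mathbb Q})$ by (7). Then $r^e\tau=0$ and $\tau^2=0$. For the remaining assertion we may assume $k=\mathbb C$, by the reduction in §4.

We use integral Hodge structures, following [Ek, Ef]. Write $H_*(X)$ for integral homology modulo torsion. Put $T=H_1(\Gamma)\otimes H_1(E)$, with its $\mathcal O$-action. For smooth projective $X$, define

$$\varepsilon[X]=\sum_i\operatorname{st}\operatorname{Hom}_{\rm HS}\big(T(i),H_{2i+2}(X)\big)\,t^i\in\operatorname{Cl}(\mathcal O)[t].$$

The integral blow-up and projective bundle formulas show that $\varepsilon$ respects Bittner's relations and satisfies $\varepsilon(\mathbb Ly)=t\varepsilon(y)$.

Only terms with $i<\dim X$ occur. By resolution of singularities, the same bound holds for every variety $X$. Thus $\varepsilon$ extends to a $\mathbb Z[t]$-linear map

$$\varepsilon:\widehat{\mathcal M}_{\mathbb C}\to\operatorname{Cl}(\mathcal O)((t^{-1})).$$

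We compute $\varepsilon(\tau)$ using (6). All conjugates of $E$ and $E_{\mathfrak l}$ are isogenous to $E$ over $\mathbb C$. By Imai's theorem, the Hodge group of $E\times\prod_\sigma\sigma\Gamma$ contains an element acting as $-1$ on $H_1(\Gamma)$ and trivially on the homology of the other factors. It acts as $-1$ on $T$. Hence the terms with $\sigma\ne1$ contribute nothing. For $\sigma=1$, only the Künneth summands involving $H_1(\Gamma)$ contribute.

For $A=E\times E_{\mathfrak l}$ we have

$$H_1(\Gamma)\otimes H_1(A)=T\oplus(\mathfrak l\otimes_{\mathcal O}T),\qquad H_3(A)\cong H_1(A)(1).$$

Imai's theorem gives $\operatorname{End}(T_{\mathbb Q})=K$. Since $\mathcal O$ is maximal, $\operatorname{End}(T)=\mathcal O$, and so $\operatorname{Hom}(T,\mathfrak l\otimes T)\cong\mathfrak l$. Therefore $\varepsilon[\Gamma\times A]=(1+t)[\mathfrak l]$. Similarly $\varepsilon[\Gamma\times E\times E]=0$. We conclude that

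$$\varepsilon(\tau)=g(t)(1+t)[\mathfrak l].$$

The class $[\mathfrak l]$ has order $r^e$, and the monic polynomial $g(t)(1+t)$ is not a zero divisor in $(\mathbb Z/r^e)[t]$. So $f(\mathbb L)\tau=0$ in $\widehat{\mathcal M}_{\mathbb C}$ forces $f\in r^e\mathbb Z[t]$. ∎

**Example.** Over $\mathbb C$ one can omit the trace and $\Gamma$, and take $T=H_1(E)$. The field $\mathbb Q(\sqrt{-15})$ has class number two, and the primes above $3$ and $5$ are both non-principal. Let $E,E'$ be the two complex elliptic curves with CM by its ring of integers. Then

$$g_{3,5}(\mathbb L)\big([E\times E']-[E\times E]\big)$$

has order exactly two and square zero in $K_0(\mathrm{Var}_{\mathbb C})$.

### 5.4. Proposition 5.1 in characteristic $p$

Apply Lemma 5.3 with $n=r^{e+2}$, obtaining $E/\mathbb F_{p^s}$ and $\mathcal O$. By Lemma 5.4, choose $\mathfrak l,\mathfrak l'$ in one class of order $r^{e+2}$, whose norms $\ell,\ell'$ are distinct odd primes, different from $p$ and not congruent to $1$ modulo $r^3$. Put

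$$m=s\cdot\operatorname{lcm}(\ell-1,\ell'-1),\qquad F=\mathbb F_{p^m}.$$

Then $r^3\nmid m$. The isogenies in Lemma 5.2 are defined over $\mathbb F_{p^s}$. Frobenius acts on their kernels through $\mathbb F_\ell^\times$ or $\mathbb F_{\ell'}^\times$, so these kernels consist of $F$-rational points.

Define $\tau\in K_0(\mathrm{Var}_{\mathbb F_p})$ by (7), with $\Gamma=\operatorname{Spec}F$. Then $r^{e+2}\tau=0$ and $\tau^2=0$.

Since $E$ is ordinary, $p\mathcal O=\mathfrak p\bar{\mathfrak p}$, where the Frobenius of $E/\mathbb F_{p^s}$ generates $\mathfrak p^s$. Thus $[\mathfrak p]$ has order prime to $r$. So $[\mathfrak l]$ still has order $r^{e+2}$ in

$$\operatorname{Cl}(\mathcal O[1/p])=\operatorname{Cl}(\mathcal O)/\langle[\mathfrak p]\rangle,$$

and the order of $m[\mathfrak l]$ in this group is divisible by $r^e$.

For the remaining assertion we may assume that $k$ is algebraically closed. We replace Hodge structures by covariant motives with coefficients in $\Lambda=\mathbb Z[1/p]$. Write $M\{i\}=M(i)[2i]$. We use the following results, which do not assume resolution of singularities.

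- **Kelly [Ke, Ch. 5].** Every $k$-variety $X$ has a motive with compact support $M^c(X)\in DM_{\rm gm}(k,\Lambda)$. Open-closed decompositions give distinguished triangles, and $M^c(X\times\mathbb A^1)\cong M^c(X)\{1\}$. For smooth projective $X$, one has $M^c(X)=M(X)$. For smooth $X$ of pure dimension $d$, one has $M^c(X)\cong M(X)^\vee\{d\}$.
- **Bondarko [Bo].** The direct-sum Grothendieck group of Chow motives with coefficients in $\Lambda$ maps isomorphically onto $K_0(DM_{\rm gm}(k,\Lambda))$. The same holds for the effective categories.

These results give an additive map $\chi:K_0(\mathrm{Var}_k)\to K_0(\mathrm{Chow}(k,\Lambda))$ with $\chi(\mathbb Ly)=\chi(y)\{1\}$.

For Chow motives $M,M'$, let $\operatorname{Num}(M,M')$ be the group of morphisms modulo numerical equivalence. It is a finitely generated torsion-free $\Lambda$-module. It vanishes if the étale homologies of $M$ and $M'$ lie in disjoint sets of degrees, because homologically trivial cycles are numerically trivial.

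An elliptic curve $A$ has $M(A)=\Lambda\oplus M_1(A)\oplus\Lambda\{1\}$, and

$$\operatorname{Num}(M_1(E),M_1(A))=\operatorname{Hom}(E,A)\otimes\Lambda.$$

In particular, $\mathcal O[1/p]$ acts on $M_1(E)$. Let $\varepsilon$ be the composite of $\chi$ with the additive map

$$[M]\longmapsto\sum_i\operatorname{st}\operatorname{Num}\big(M_1(E)\{i\},M\big)\,t^i\in\operatorname{Cl}(\mathcal O[1/p])[t^{\pm1}].$$

Then $\varepsilon(\mathbb Ly)=t\varepsilon(y)$.

If $X$ is smooth of pure dimension $d$, then $\chi[X]$ is an integer combination of classes $[Q^\vee\{d\}]$ with $Q$ an effective Chow motive. These motives have homology in degrees at most $2d$, whereas $M_1(E)\{i\}$ has homology in degree $2i+1$. So only terms with $i<d$ occur in $\varepsilon[X]$. Every variety over $k$ has a stratification by smooth varieties, so $\varepsilon$ extends to

$$\varepsilon:\widehat{\mathcal M}_k\to\operatorname{Cl}(\mathcal O[1/p])((t^{-1})).$$

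Let $\sigma\in\operatorname{Gal}(F/\mathbb F_p)$, and give $\sigma E$ the transported $\mathcal O$-action. An iterate of the relative Frobenius is an $\mathcal O$-linear isogeny $E\to\sigma E$. Since $\operatorname{End}_k(E)=\mathcal O$, the module $\mathfrak c_\sigma=\operatorname{Hom}_k(E,\sigma E)$ has rank one, and the actions of $\mathcal O$ through source and target agree. Moreover $\sigma E_{\mathfrak l}=\mathfrak l\otimes\sigma E$, so

$$\operatorname{Hom}_k(E,\sigma E_{\mathfrak l})\cong\mathfrak l\otimes\mathfrak c_\sigma.$$

For elliptic curves $A,A'$, the part of $M(A\times A')$ with homology in odd degrees is

$$(M_1(A)\oplus M_1(A'))\otimes(\Lambda\oplus\Lambda\{1\}),$$

and the even part does not contribute to $\varepsilon$. It follows that

$$\varepsilon\big([\sigma E\times\sigma E_{\mathfrak l}]-[\sigma E\times\sigma E]\big)=(1+t)[\mathfrak l].$$

Summing over the $m$ automorphisms $\sigma$ gives

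$$\varepsilon(\tau)=g(t)(1+t)\cdot m[\mathfrak l].$$

The order of $m[\mathfrak l]$ is divisible by $r^e$, and $g(t)(1+t)$ is monic. Hence $f(\mathbb L)\tau=0$ in $\widehat{\mathcal M}_k$ forces $f\in r^e\mathbb Z[t]$. ∎

### 5.5. Conclusion

Let $R$ be one of the rings in (1). Suppose first that $N=r^e$ is a prime power. Let $I\subset\mathbb Z[t]$ be the annihilator of the image in $R$ of the element $\tau$ of Proposition 5.1. Since $R$ maps to $\widehat{\mathcal M}_k$,

$$(r^{e+2})\subset I\subset(r^e).$$

Let $d\geq e$ be the largest integer with $I\subset(r^d)$. Choose $v\in\mathbb Z[t]\setminus(r)$ with $r^dv\in I$, and put

$$\tau'=r^{d-e}v(\mathbb L)\tau\in R.$$

Then $\tau'^2=0$ and $r^e\tau'=0$. If $f(\mathbb L)\tau'=0$, then $r^{d-e}vf\in(r^d)$. Since $r$ is a prime element of $\mathbb Z[t]$ not dividing $v$, this gives $f\in(r^e)$. So the annihilator of $\tau'$ is exactly $(r^e)$.

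For general $N$, add the elements obtained for the prime-power factors of $N$. Products of distinct summands vanish, because their additive orders are coprime. The sum therefore has square zero, and its annihilator is $N\mathbb Z[t]$ by the Chinese remainder theorem. This proves Theorem A. ∎
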